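\documentclass[a4paper,UKenglish]{lipics-v2018}
\usepackage{microtype}
\title{Largest Weight Common Subtree Embeddings in Nearly Quadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Common Subtree Embeddings in Nearly Quadratic Time}
\nolinenumbers
\hideLIPIcs

\newcommand{\Oh}{\mathcal O}
\newcommand{\Ot}{\widetilde{\mathcal O}}
\newcommand{\TabL}{\mathcal L}
\newcommand{\trtr}{\curlywedge}
\newcommand{\tsk}{\diamond}
\newcommand{\one}{\mathbf 1}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\mwm}{\operatorname{mwm}}

\begin{document}
\maketitle

\begin{abstract}
A largest weight common subtree embedding measures the similarity of two labeled trees $T$ and $T'$ under a real weight function on pairs of labels and a penalty for skipped vertices. Droschinsky, Kriege and Mutzel compute such an embedding in time $\Oh(|T|\,|T'|\Delta)$, where $\Delta$ is the smaller of the two maximum degrees. We reduce this to expected time $\Oh(|T|\,|T'|\polylog\Delta)$ on a real RAM, for rooted and unrooted trees and arbitrary real weights. The bound is optimal up to the factor $\polylog\Delta$. For two stars the problem contains the assignment problem, and our main tool is a new algorithm for the latter. It solves a $k\times k$ instance with real costs exactly in an expected number of $\Oh(k^2\polylog k)$ arithmetic operations, regardless of the magnitude and precision of the costs. This improves on the $\Oh(k^3)$ bound of the Hungarian method.
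\end{abstract}

\section{Introduction}
Molecules and evolutionary histories are often modeled as labeled trees and compared through a large substructure which they share. In a \emph{common subtree embedding} an edge of this substructure may correspond to a whole path in either tree. Gupta and Nishimura~\cite{GN} found a largest such embedding of two unlabeled rooted trees of order $n$ in time $\Oh(n^{2.5}\log n)$, and Kao et al.~\cite{KLST01} treated labeled trees in which only equal labels may be mapped to each other. Droschinsky, Kriege and Mutzel~\cite{DKM18} introduced the \emph{largest weight common subtree embedding} (LaWeCSE), which allows any real weight on a pair of labels and charges a penalty for each skipped vertex. With $\Delta=\min\{\Delta(T),\Delta(T')\}$, they obtained time $\Oh(|T|\,|T'|\Delta)$ for rooted and unrooted trees. For rooted trees and integral weights at most $C$ they obtained time $\Oh(|T|\,|T'|\sqrt\Delta\log(C\min\{|T|,|T'|\}))$, and they asked whether integral weights also permit an improvement for unrooted trees.

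All these algorithms spend most of their time on weighted bipartite matchings. For integral weights, matchings can now be computed in nearly linear time on dense graphs~\cite{BLN} and in almost linear time in general~\cite{CKL}, with additional factors depending on $\log C$. These results speed up tree comparison when the weights have few bits, but they give no bound for real weights. There the obstacle is the assignment problem: it was observed in~\cite{DKM16} that a faster algorithm for trees of unbounded degree would improve on the cubic time of the Hungarian method. The corresponding barrier for shortest paths with negative real lengths was broken by Fineman~\cite{Fin}, and that problem has since been solved in time $n^{2+o(1)}$~\cite{KS,LLZ} and then in almost linear time~\cite{HLLZ}. We are not aware of a truly subcubic algorithm for the assignment problem with real costs, nor of an improvement of the bound $\Oh(|T|\,|T'|\Delta)$ for real weights.

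\subparagraph{Our contribution.}
We give a Las Vegas algorithm which computes a LaWeCSE of two rooted or unrooted trees with real weights in expected time $\Oh(|T|\,|T'|\polylog\Delta)$ (Theorem~\ref{thm:main}). Here $\polylog\Delta$ stands for a fixed power of $\log(\Delta+2)$. There is no factor depending on the weights or on $\log|T|$, and $\Omega(|T|\,|T'|)$ time is necessary. In particular, the bound for unrooted trees can be improved without assuming integrality. The result rests on an algorithm for the $k\times k$ assignment problem with real costs which takes expected time $\Oh(k^2\polylog k)$ (Theorem~\ref{thm:assign}).

The assignment algorithm is a dual potential reduction method, and it uses several known ideas. Improving a dual solution along cuts is due to van den Brand et al.~\cite{BCK}, and Li~\cite{Li} combined such steps with edge sampling. Our barrier is a variant of the hybrid volumetric barrier of Vaidya and Atkinson~\cite{VA}; see also~\cite{LS}. We alternate between centering and predictor steps as in~\cite{MTY}. Long steps which make the number of iterations independent of the costs go back to Vavasis and Ye~\cite{VY}. Expander decompositions were used in~\cite{BLN} to sample edges and to detect changing slacks. We add two ingredients. The first is a predictor step, obtained by $\ell_1$-regression on a sparse sample, which may cross any number of cost scales and is paid for by a potential whose range does not depend on the costs. The second is a data structure which follows the slacks through such steps.

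\section{Preliminaries}
\label{sec:prel}
We write $|G|$ for the number of vertices of a graph $G$, $\Delta(G)$ for its maximum degree and $N(v)$ for the neighbors of a vertex. In a rooted tree $T$, the children of $u$ are $C(u)$ and the subtree rooted at $u$ is $T_u$. A maximum weight matching is abbreviated MWM, and its weight is $\mwm(G)$.

We work on a real RAM with random bits, where addition, subtraction, multiplication, division and comparison take unit time. No floor operation on reals is used. For graphs on at most $n$ vertices, $\Ot$ hides a power of $\log n$, and \emph{with high probability} (w.h.p.) means with probability $1-n^{-c}$ for a constant $c$ of our choice. A random choice with prescribed real probabilities is simulated with $\Oh(\log n)$ random bits, and the error is included in the failure probability.

For a graph $(V,E)$ with oriented edges, $B$ is the incidence matrix, so $(Bf)_{uv}=f_u-f_v$ for $f\in\mathbb R^V$. The set of edges with exactly one end in $S$ is $\partial S$. For a vector $a$ and an index set $S$ let $a(S)=\sum_{i\in S}a_i$. For edge weights $a\ge0$ let $\|d\|_a=\sum_e a_e|d_e|$; in $\|d\|_{a,Y}$ the sum is restricted to $e\in Y$. The \emph{signed cost} of a walk under a vector $c$ counts $c_e$ for a forward and $-c_e$ for a backward edge. A closed walk has the same signed cost under $c$ and under $c+B\pi$.

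We need three results on undirected graphs. In the first two, real weights can be rounded to integers of polylogarithmic length by binary search.

\begin{lemma}[Congestion approximators, \cite{RST,Peng,LRW}]
\label{lem:approx}
There is $\alpha=\log^{\Oh(1)}n$, $\alpha\ge1$, with the following property. For a connected graph with $n$ vertices, $m$ edges and positive weights $a$ of polynomially bounded ratio, we can compute in time $\Ot(m)$ a laminar family $\mathcal S$ of nonempty proper vertex sets such that w.h.p.
\begin{equation}
\label{eq:approx}
|g^\top f|\le\alpha\,\|Bf\|_a\max_{S\in\mathcal S}\frac{|g(S)|}{a(\partial S)}\qquad\text{for all $f,g\in\mathbb R^V$ with $g(V)=0$.}
\end{equation}
\end{lemma}
The usual formulation says that there is a flow $x$ with $B^\top x=g$ whose congestion is at most $\alpha$ times the maximum. Inequality~\eqref{eq:approx} follows from $g^\top f=x^\top Bf$.

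Given conductances on the edges, the \emph{leverage} of an edge is its conductance times the effective resistance between its ends. By Kirchhoff's theorem, it is the probability that the edge lies in a spanning tree drawn with probability proportional to the product of its conductances.

\begin{lemma}[\cite{SS,Tropp}]
\label{lem:ss}
Consider a connected graph with $n$ vertices, $m$ edges and conductances of ratio at most $2^{\polylog n}$, and let $1/\polylog n\le\zeta<1$.
\begin{enumerate}
\item[i)] Keep each edge independently with a probability which is $1$ or at least $C\zeta^{-2}\log n$ times its leverage, for a large constant $C$, and divide its conductance by this probability. Then w.h.p.\ all effective resistances are preserved within a factor $1\pm\zeta$.
\item[ii)] In time $\Ot(m)$ we can build a structure which w.h.p.\ returns the effective resistance of every vertex pair within a factor $1\pm\zeta$, in time $\Ot(1)$ per pair.
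\end{enumerate}
\end{lemma}

The \emph{volume} of a vertex set is the sum of its degrees. A connected unweighted graph is a \emph{$\phi$-expander} if, for every vertex set $S$ of at most half the total volume, $|\partial S|$ is at least $\phi$ times the volume of $S$.

\begin{lemma}[\cite{SW}]
\label{lem:sw}
\begin{enumerate}
\item[i)] The vertices of a graph with $m$ edges can be partitioned in time $\Ot(m/\phi)$ such that, with probability $1-m^{-c}$, every part induces a $\phi$-expander and $\Oh(\phi m\log^3m)$ edges join different parts.
\item[ii)] Let a $\phi$-expander with $m$ edges undergo at most $\phi m/10$ online edge deletions. We can maintain a growing set of \emph{pruned} vertices such that after $j$ deletions its volume is at most $8j/\phi$ and the other vertices induce a $\phi/6$-expander. This is deterministic and takes total time $\Ot(j/\phi^2)$.
\end{enumerate}
\end{lemma}

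We also use two standard consequences of Cheeger's inequality for a $\phi$-expander. With unit conductances, the effective resistance between $u$ and $v$ is $\Oh(\phi^{-2})(1/\deg u+1/\deg v)$. After $\Oh(\phi^{-2}\log n)$ steps from any start, the lazy random walk is at each vertex with at least half its stationary probability.

\section{Droschinsky, Kriege and Mutzel's algorithm}
\label{sec:dp}
This section defines the problem and recalls the recursion of~\cite{DKM18} in a form which covers rooted and unrooted trees.

\begin{definition}[Largest Weight Common Subtree Embedding; LaWeCSE]
A \emph{topological embedding} of a rooted tree $S$ in a rooted tree $T$ is an injective map $\psi\colon V(S)\to V(T)$ which sends the children of each vertex $a$ into the subtrees of pairwise different children of $\psi(a)$. A \emph{common subtree embedding} of $T$ and $T'$ consists of a tree $S$ and topological embeddings $\psi,\psi'$ of $S$ in $T$ and $T'$.

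Let $\omega$ assign a value in $\mathbb R\cup\{-\infty\}$ to each pair of vertices and each pair of edges of $T$ and $T'$ through their labels, and let $p\in[0,\infty]$. A vertex $a$ of $S$ contributes $\omega(\psi(a),\psi'(a))$ to the \emph{weight} of the embedding. An edge of $S$ corresponds to a path in each tree. It contributes $\omega(e,e')$ if these paths are single edges $e,e'$, and otherwise $-p$ times the total number of their inner vertices. A \emph{LaWeCSE} is a common subtree embedding of largest weight. For unrooted trees we also maximize over the two roots.
\end{definition}

\subparagraph{The recursion.}
If $T$ is unrooted, we root it arbitrarily. For $v\in V(T')$ and $a\in N(v)\cup\{\bot\}$ let $T'_{a,v}$ be the component of $T'-a$ containing $v$, rooted at $v$; removing $\bot$ has no effect. Let $\TabL(u,a,v,\trtr)$ be the largest weight of an embedding of $T_u$ and $T'_{a,v}$ which maps $u$ to $v$. Let $\TabL(u,a,v,\tsk)$ be the largest weight of any other embedding of these trees, after subtracting $p$ for each vertex above its topmost mapped vertex in $T_u$ and in $T'_{a,v}$. Let $\TabL(u,a,v)$ be the larger of the two values. An empty maximum is $-\infty$.

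Let $G_{uv}$ be the complete bipartite graph on $C(u)\sqcup N(v)$ in which $xy$ has weight $\max\{\TabL(x,v,y,\trtr)+\omega(ux,vy),\ \TabL(x,v,y,\tsk)\}$.

\begin{lemma}[\cite{DKM18}]
\label{lem:rec}
The table satisfies
\begin{align*}
\TabL(u,a,v,\trtr)&=\omega(u,v)+\mwm(G_{uv}-a),\\
\TabL(u,a,v,\tsk)&=\max\Bigl\{\max_{x\in C(u)}\TabL(x,a,v),\ \max_{y\in N(v)\setminus\{a\}}\TabL(u,v,y)\Bigr\}-p.
\end{align*}
For rooted trees, the weight of a LaWeCSE is the largest entry $\TabL(u,a,v,\trtr)$ in which $a$ is the parent of $v$, or $\bot$ if $v$ is the root. For unrooted trees it is the maximum of all entries $\TabL(u,\bot,v,\trtr)$ and all values $\TabL(x,v',v)+\TabL(x',v,v')-p$, where $x\ne x'$ are siblings in $T$ and $vv'\in E(T')$.
\end{lemma}
The first equation pairs the branches below $u$ and $v$, and the second skips $u$ or $v$. The two cases for unrooted trees distinguish whether the topmost vertex of $T$ used by the embedding is mapped or is an inner vertex of a path.

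\begin{theorem}[Droschinsky, Kriege, Mutzel, \cite{DKM18}]
A LaWeCSE of two rooted or unrooted trees can be found in time $\Oh(|T|\,|T'|\Delta)$.
\end{theorem}

\section{The Assignment Problem with Real Costs}
\label{sec:assign}
Consider the complete bipartite graph on $V=U\sqcup U'$ with $|U|=|U'|=k$ and $n=2k$. Its edges are oriented from $U$ to $U'$ and have real costs $c$.

\begin{theorem}
\label{thm:assign}
In expected time $\Oh(k^2\polylog k)$ we can compute a perfect matching $M$ and $\pi\in\mathbb R^V$ such that $c+B\pi$ is nonnegative and vanishes on $M$. In particular, $M$ has minimum cost.
\end{theorem}

We assume that $n$ exceeds a large constant, and use the Hungarian method otherwise. Sect.~\ref{sec:pot} introduces the potential function. Sect.~\ref{sec:sample} shows how to work on a sample of $\Ot(n)$ edges, and Sect.~\ref{sec:alg} presents the algorithm. One data structure is deferred to Sect.~\ref{sec:ds}.

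\subsection{The potential function}
\label{sec:pot}

\subparagraph{Removing degeneracy.}
Let $b_u=k+2$ for $u\in U$. Let $b_v=-(k+1)$ for $v\in U'$, except for one vertex $v_0$ with $b_{v_0}=-(2k+1)$. Then $b(V)=0$ and $Q:=b(U)\le n^2$. For the analysis we fix an integral optimal solution $x^*$ of
\[
\min\{c^\top x\mid B^\top x=b,\ x\ge0\}
\]
and an optimal dual slack $s=c+B\pi^*\ge0$. Thus $s$ vanishes on the support of $x^*$.

\begin{lemma}
\label{lem:support}
The support of $x^*$ is a connected spanning subgraph and contains a perfect matching.
\end{lemma}
\begin{proof}
A component which avoids $v_0$ and has $i$ vertices in $U$ and $j$ in $U'$ satisfies $i(k+2)=j(k+1)$. Then $k+1$ divides $i$, so $i=j=0$. Hence there is only one component. If $i\ge1$ vertices of $U$ have $j$ neighbors in the support, then $i(k+2)\le j(k+1)+k<(j+1)(k+1)$. So $j\ge i$, and Hall's theorem applies.
\end{proof}
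It therefore suffices to find $s$. Moreover, every vector $c+B\pi$ which vanishes on the support of $x^*$ equals $s$.

\subparagraph{Parameters.}
With $\alpha$ from Lemma~\ref{lem:approx} and a large constant $C$, let
\begin{gather*}
Z=n^2,\qquad \nu=\lceil4\log_2n\rceil,\qquad \varepsilon=10^{-5},\qquad \xi=\frac{\varepsilon}{20\alpha},\\
\kappa=\frac{\xi}{10\nu},\qquad K=\frac{C\nu^3}{\xi^2},\qquad \theta=\frac{\kappa}{16K}.
\end{gather*}
Apart from $Z$, these numbers and their inverses are $\Ot(1)$. We have $\theta\le\xi\kappa$ and $200\theta\le\varepsilon\kappa/4$.

\subparagraph{States.}
A \emph{state} consists of a number $\beta\ge0$, a vector $y\in\mathbb R^V$ and a set $E$ of \emph{live} edges. Its \emph{slack} is $z=\beta c+By$. The state is \emph{valid} if $E$ contains the support of $x^*$ and $n^{-4}\le z_e\le\frac32Z$ for all $e\in E$. In what follows the state is valid, and cuts, norms and inequalities between edge vectors refer to the connected graph $(V,E)$. We define
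\[
\Psi_E(z)=\frac1\nu\ln\sum_F\prod_{e\in F}\Bigl(\frac{2Z}{z_e}\Bigr)^{\nu}+\frac1n\sum_{e\in E}\ln\frac{2Z}{z_e},
\qquad
\Phi=x^{*\top}z+\Psi_E(z),
\]
where $F$ ranges over the spanning trees of $(V,E)$. Both summands of $\Phi$ are nonnegative. The algorithm never evaluates $\Phi$. It starts with all edges live, $\beta=0$ and $y=\one_U/Q$. Then every slack is $1/Q$, and $\Phi\le\Phi_0$ for a number $\Phi_0=\Oh(n\log n)$ which does not depend on $c$.

Let $\tau_e$ be $1/n$ plus the leverage of $e$ for the conductances $z_e^{-\nu}$, and let $w_e=\tau_e/z_e$. Then $\nabla\Psi_E(z)=-w$ and $\tau(E)\le2n$. The following lemma shows that the norm $\|\cdot\|_w$ controls each single entry of $Bf$, even if a light set of edges is ignored. Call a spanning tree $F$ \emph{good} if for every $e\in E$ all edges $e'$ on the path in $F$ between the ends of $e$ satisfy $z_{e'}\le2z_e$.

\begin{lemma}
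\label{lem:trees}
\begin{enumerate}
\item[i)] There is a distribution on at most $n^2$ good trees which contains each edge $e$ with probability at most $2\tau_e$.
\item[ii)] If $Y\subseteq E$ and $\tau(Y)\le1/4$, then $|(Bf)_e|\le4z_e\|Bf\|_{w,E\setminus Y}$ for all $f$ and all $e\in E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Draw $F$ with probability proportional to $\prod_{e\in F}z_e^{-\nu}$, so that $\Pr[e\in F]\le\tau_e$. Fix $e,e'$ with $z_{e'}>2z_e$. On the trees in which $e'$ lies on the path between the ends of $e$, the map $F\mapsto F-e'+e$ is injective and multiplies the probability by more than $2^\nu$. Hence $F$ fails to be good with probability at most $|E|^22^{-\nu}\le1/16$. Conditioning on good trees and applying Carath\'eodory's theorem to the vector of marginals proves i).

With probability at least $1/2$ the tree $F$ is good and avoids $Y$. In this case
\[
\frac{|(Bf)_e|}{z_e}\le2\sum_{e'\in F\setminus Y}\frac{|(Bf)_{e'}|}{z_{e'}}.
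\]
The right-hand side is nonnegative and has expectation at most $2\|Bf\|_{w,E\setminus Y}$. This proves ii).
\end{proof}

\subparagraph{Steps.}
A \emph{step} replaces $z$ by $z+d$, where $d=\eta c+B\pi$, $\eta\ge0$ and $d\ge-\kappa z$. Slacks may grow by arbitrarily large factors. We therefore measure any edge vector $d$ by its \emph{truncated size}
\[
\Gamma(d)=\sum_{e\in E}\tau_e\min\{\kappa,|d_e|/z_e\}.
\]
This function is subadditive and at most $\|d\|_w$. For a step $d$ let $\bar d=\min\{d,\kappa z\}$, entry by entry. Then $\|\bar d\|_w=\Gamma(d)$. We define
\[
D(d)=x^{*\top}d-w^\top\bar d+\xi\Gamma(d).
\]

\begin{lemma}
\label{lem:step}
For every step $d$ we have $x^{*\top}(z+d)\le\Phi+D(d)$. For every connected spanning $E'\subseteq E$ we also have $x^{*\top}(z+d)+\Psi_{E'}(z+d)\le\Phi+D(d)$.
\end{lemma}
\begin{proof}
On the segment from $z$ to $z+\bar d$ each slack changes by a factor in $[1-\kappa,1+\kappa]$. By Rayleigh monotonicity, each $w_e$ then increases or decreases by a factor of at most $(\frac{1+\kappa}{1-\kappa})^{\nu+1}\le1+\xi$. Integration gives
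\[
x^{*\top}(z+d)+\Psi_E(z+\bar d)\le\Phi+D(d).
\]
Since $z+\bar d\le2Z$, we have $0\le\Psi_{E'}(z+\bar d)\le\Psi_E(z+\bar d)$. Finally $\Psi_{E'}(z+d)\le\Psi_{E'}(z+\bar d)$, because $\Psi_{E'}$ is nonincreasing in each slack.
\end{proof}

A step along $s$ leaves $x^{*\top}z$ unchanged and lowers $\Psi_E$, but $s$ is unknown. Call the state \emph{centered} if
\[
|b^\top f-w^\top Bf|\le\varepsilon\|Bf\|_w\qquad\text{for all }f\in\mathbb R^V.
\]
The next lemma is the core of the analysis. In a centered state, every step of small truncated size does almost as well as the step along $s$ which increases $\beta$ by the same amount.

\begin{lemma}
\label{lem:predict}
Let the state be centered and let $d=\eta c+B\pi$ be a step with $\Gamma(d)\le\varepsilon\kappa/4$. Then
\[
D(d)\le-\tfrac12\Gamma(\eta s)+4\varepsilon\Gamma(d).
\]
\end{lemma}
\begin{proof}
Write $d=\eta s+Bf$. Since $x^{*\top}s=0$, we have $x^{*\top}d=b^\top f$. Let $Y=\{e\in E\mid d_e>\kappa z_e\}$, so $\tau(Y)\le\Gamma(d)/\kappa\le\varepsilon/4$. Put $\sigma=\|\eta s\|_{w,E\setminus Y}$ and $A=\|Bf\|_{w,E\setminus Y}$. Then $A\le\Gamma(d)+\sigma$, and Lemma~\ref{lem:trees} gives $\|Bf\|_{w,Y}\le4\tau(Y)A\le\varepsilon A$.

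Outside $Y$ we have $Bf-\bar d=-\eta s\le0$, and on $Y$ we have $\bar d=\kappa z$. Therefore $w^\top(Bf-\bar d)\le-\sigma-\kappa\tau(Y)+\varepsilon A$. Using centrality, $\|Bf\|_w\le2A$ and $\xi\le\varepsilon$, we obtain
\[
D(d)\le-\sigma-\kappa\tau(Y)+3\varepsilon A+\varepsilon\Gamma(d)\le-(1-3\varepsilon)\bigl(\sigma+\kappa\tau(Y)\bigr)+4\varepsilon\Gamma(d).
\]
The claim follows from $\Gamma(\eta s)\le\sigma+\kappa\tau(Y)$.
\end{proof}

\subsection{Working on a sample}
\label{sec:sample}
Suppose that estimates $\hat\tau_e\in(1\pm\xi/2)\tau_e$ have been fixed for all live edges. A \emph{sample of rate $K$} is a set $H$ containing each $e\in E$ independently with probability $q_e=\min\{1,K\hat\tau_e\}$. W.h.p.\ it has $\Oh(Kn)$ edges. Let $\tilde w_e=\hat\tau_e/(q_ez_e)$ for $e\in H$, and $\tilde w_e=0$ otherwise. The positive entries of $\tilde w$ have polynomially bounded ratio. We need the sample to preserve both directions of each cut. To prove this we count cuts by means of spanning trees, as Karger~\cite{Karger} does.

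\begin{lemma}
\label{lem:sparse}
W.h.p., for all $f\in\mathbb R^V$,
\[
|(\tilde w-w)^\top Bf|\le\xi\|Bf\|_w\qquad\text{and}\qquad\bigl|\|Bf\|_{\tilde w}-\|Bf\|_w\bigr|\le\xi\|Bf\|_w.
\]
In particular, $(V,H)$ is connected.
\end{lemma}
\begin{proof}
By integrating over the level sets of $f$, it suffices to treat $f=\one_S$. Replacing $w$ by $\mathbb E\tilde w$ causes an error of at most $\frac\xi2w(\partial S)$, so it remains to bound the sampling error by the same amount. Split $E$ into $h=\Oh(\log n)$ classes $E_\lambda=\{e\mid\lambda\le z_e<2\lambda\}$, where $\lambda$ is a power of two.

Fix $\lambda$ and a set $S$ whose cut meets $E_\lambda$, and let $j=\lfloor8\lambda w(\partial S)\rfloor$. Lemma~\ref{lem:trees}\,ii) gives $j\ge1$. One of the trees $F$ from Lemma~\ref{lem:trees}\,i) satisfies $\sum_{e\in F\cap\partial S}1/z_e\le2w(\partial S)$. Thus at most $j$ edges of $F\cap\partial S$ have slack below $4\lambda$. Since $F$ is good, these edges and their signs in $B\one_S$ determine $B\one_S$ on all of $E_\lambda$. For given $\lambda$ and $j$ there are consequently at most $n^2(2n)^j$ possible restrictions of $B\one_S$ to $E_\lambda$.

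Let $P$ be the set of positive entries, or the set of negative entries, of one such restriction. The variable $\lambda\tilde w(P)$ has mean at most $2\lambda w(\partial S)\le j$. Its nonconstant terms are independent and lie in $[0,1/K]$. With $\zeta=\xi/(32h)$, Chernoff's bound shows that it deviates from its mean by more than $\zeta j$ with probability at most $2\exp(-\zeta^2jK/3)$. For large $C$ we may take a union bound over all $\lambda$, $j$ and $P$. Summing over both signs and all classes, the sampling error of each cut is then at most $2h\cdot8\zeta w(\partial S)=\frac\xi2w(\partial S)$.
\end{proof}

On the sample we can solve an $\ell_1$-regression problem with a purely multiplicative error. The method is Sherman's preconditioning by a congestion approximator~\cite{Sherman}.

\begin{lemma}
\label{lem:regress}
Consider a connected graph with $m$ edges, positive weights $a$, real costs $c$ and a laminar family $\mathcal S$ satisfying~\eqref{eq:approx}. In time $\Ot(m)$ we can compute $\pi$ with $\|c+B\pi\|_a\le2\mu$, where $\mu=\min_{\pi'}\|c+B\pi'\|_a$.
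\end{lemma}
\begin{proof}
Let $r^*=c+B\pi'$ attain $\mu$. Start with the vector $r=c+B\pi$ which vanishes on a maximum weight spanning tree. For any other edge $e$, the value $r_e$ is the signed cost of its fundamental cycle under $r^*$, and $e$ is a lightest edge of this cycle. Hence $a_e|r_e|\le\mu$ and $\|r\|_a\le m\mu$. It suffices to replace a given $r\ne0$, in time $\Ot(m)$, by a vector $r+Bf$ of norm at most $\mu+\|r\|_a/4$, and to repeat this $\Oh(\log m)$ times.

Let $g_1,\dots,g_J$ be the $\Oh(n)$ vectors $\pm B\one_S/a(\partial S)$, $S\in\mathcal S$, and let $R=2\alpha\|r\|_a$. The vector $r^*-r=Bf^*$ has norm at most $2\|r\|_a$. It lies in the convex hull of the vectors $Rg_j$. Otherwise some $x$ would satisfy $x^\top Bf^*>R\max_jx^\top g_j$, which contradicts~\eqref{eq:approx} for $g=B^\top x$.

So the convex function $t\mapsto\|r+R\sum_jt_jg_j\|_a$ has minimum $\mu$ on the probability simplex. It has subgradients with entries in $[-R,R]$. As $\mathcal S$ is laminar, a function value and such a subgradient can be computed in time $\Oh(m)$. After $i$ rounds of multiplicative weights~\cite{AHK} on these subgradients, the best iterate is within $\Oh(R\sqrt{\log J/i})$ of the minimum. For $i=\Oh(\alpha^2\log n)$ this is at most $\|r\|_a/4$.
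\end{proof}

\subsection{The algorithm}
\label{sec:alg}
We store $\beta$ and $y$, so that any single slack is available in constant time. Likewise, a vector $\eta c+B\pi$ is stored as $(\eta,\pi)$. We cannot afford to scan $E$ in every iteration and use three operations instead.
\begin{itemize}
\item \emph{Sample} fixes estimates $\hat\tau$ for the current state and draws a constant number of independent samples of rates $\Ot(1)$.
\item \emph{Probe} receives $d=\eta c+B\pi$ with $\eta\ge0$. It returns a set of live edges which includes all those with $|d_e|>\kappa z_e$. For $r=c+B\pi$ we also allow $d=\infty\cdot r$, which means $\eta r$ for a sufficiently large $\eta$.
\item \emph{Move} performs a step $td$, $0\le t\le1$, for the finite vector $d$ just probed. It then removes from $E$ some edges of slack greater than $Z$, including all those of slack greater than $\frac32Z$.
\end{itemize}

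\begin{lemma}
\label{lem:ds}
Consider $I\le n^2$ iterations, each of which starts in a valid state, calls each operation at most once in the above order, and probes a vector $d$ with $\Gamma(d)\le1$. W.h.p.\ all operations are correct and take total time $\Ot(n^2+In)$, including their output. The arguments may depend on all earlier random choices.
\end{lemma}

The proof is given in Sect.~\ref{sec:ds}. One iteration of the algorithm works as follows.
\begin{enumerate}
\item Draw a sample $H$ of rate $K$ and a sample $H'$ of rate $K'=C\nu/\theta$. Compute the family $\mathcal S$ of Lemma~\ref{lem:approx} for $(H,\tilde w)$, and let $g=b-B^\top\tilde w$.
\item If $\tilde w(E)>2Q$, let $S=U$. Otherwise search for $S\in\mathcal S$ with $|g(S)|>10\xi\tilde w(\partial S)$. If either rule yields a set $S$, probe and perform the \emph{cut step}
\[
d=-\operatorname{sgn}(g(S))\,\frac{\kappa}{5\tilde w(\partial S)}\,B\one_S
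\]
and end the iteration.
\item Compute $r=c+B\pi$ by applying Lemma~\ref{lem:regress} to $(H,\tilde w)$. With $q'_e$ the sampling probabilities of $H'$, let
\[
\Gamma'(d)=\sum_{e\in H'}\frac{\hat\tau_e}{q'_e}\min\{\kappa,|d_e|/z_e\},\qquad \eta_0=\sup\{\eta\ge0\mid\Gamma'(\eta r)\le100\theta\}.
\]
\item Probe $\eta_0r$. Let $\eta$ be the minimum of $\eta_0$ and the values $\kappa z_e/|r_e|$ of the returned edges with $r_e<0$. If $\eta=\infty$, stop and return $\pi$. Otherwise perform the \emph{predictor step} $\eta r$.
\end{enumerate}
The function $\eta\mapsto\Gamma'(\eta r)$ is piecewise linear with at most $|H'|$ breakpoints. Hence an iteration takes time $\Ot(n)$ apart from the time covered by Lemma~\ref{lem:ds}. By the guarantee of Probe, $\eta$ is the largest value up to $\eta_0$ for which $\eta r\ge-\kappa z$ holds on all live edges.

The sample $H'$ is independent of $r$, and w.h.p.
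\begin{equation}
\label{eq:search}
\Gamma(\eta_0r)\le200\theta,\qquad\text{and}\qquad\eta'\le\eta_0\ \text{ whenever }\ \Gamma(\eta'r)\le50\theta.
\end{equation}
Indeed, $\Gamma(\eta'r)$ and $\Gamma'(\eta'r)$ are continuous, nondecreasing and eventually constant in $\eta'$, and the nonconstant random terms of $\Gamma'$ lie in $[0,1/K']$. It suffices to apply Chernoff's bound at the largest $\eta'\le\infty$ with $\Gamma(\eta'r)\le50\theta$, and at one $\eta'$ with $\Gamma(\eta'r)=200\theta$ if such a value exists.

We speak of a \emph{failure} if one of the statements made w.h.p.\ does not hold.

\begin{lemma}
\label{lem:iter}
For every valid state and all estimates $\hat\tau$ there is an event of probability at least $3/4$, in which we call the iteration \emph{lucky}, such that the following holds unless a failure occurs.
\begin{enumerate}
\item[i)] The probed vector has truncated size at most $1$. If the iteration stops, then $r=s$. Otherwise it performs a step $d$ with $D(d)\le\theta/20$.
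\item[ii)] A lucky iteration stops or performs a step $d$ with $D(d)\le-\theta/4$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a cut step first. The inequality $|g(S)|>10\xi\tilde w(\partial S)$ also holds under the first rule, since $g(U)=Q-\tilde w(E)$ and $\partial U=E$. By Lemma~\ref{lem:sparse} we have $\|d\|_w\le\kappa/4$. So Lemma~\ref{lem:trees} gives $|d|\le\kappa z$, and $d$ is a step with $\bar d=d$. As $(x^*-\tilde w)^\top B\one_S=g(S)$, we get
\[
D(d)\le(x^*-\tilde w)^\top d+2\xi\|d\|_w\le-2\xi\kappa+\xi\kappa/2\le-\theta.
\]
Thus a cut step satisfies both claims.

Now assume that no set $S$ is found. Then~\eqref{eq:approx} gives $|g^\top f|\le\frac\varepsilon2\|Bf\|_{\tilde w}$ for all $f$, and by Lemma~\ref{lem:sparse} the state is centered. By~\eqref{eq:search} and Lemma~\ref{lem:predict}, every finite $\eta'\in[0,\eta]$ satisfies
\begin{equation}
\label{eq:gain}
D(\eta'r)\le-\tfrac12\Gamma(\eta's)+800\varepsilon\theta\le-\tfrac12\Gamma(\eta's)+\theta/20.
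\end{equation}
This proves i) for $\eta<\infty$. If $\eta=\infty$, then $r\ge0$ on $E$. Moreover $D(\eta'r)\ge\eta'x^{*\top}r-200\theta$, so letting $\eta'$ grow in~\eqref{eq:gain} shows $x^{*\top}r\le0$. Hence $r$ vanishes on the support of $x^*$, and $r=s$.

For ii) we distinguish two cases, which depend only on the state.

First, assume that $\Gamma(\eta_1s)=\theta$ for some $\eta_1$. Let $Y=\{e\in E\mid\eta_1s_e>\kappa z_e\}$. Then $\tau(Y)\le\theta/\kappa$, so $H$ meets $Y$ with probability at most $2K\theta/\kappa=1/8$. The expectation of $\|\eta_1s\|_{\tilde w,E\setminus Y}$ is at most $2\theta$. By Markov's inequality, $\|\eta_1s\|_{\tilde w}\le16\theta$ therefore holds with probability at least $3/4$. This is the lucky event. Suppose it occurs, and write $\eta_1r=\eta_1s+Bf$. Since $\|r\|_{\tilde w}\le2\|s\|_{\tilde w}$, we have $\|Bf\|_{\tilde w}\le48\theta$ and thus $\|Bf\|_w\le49\theta$. It follows that $\Gamma(\eta_1r)\le50\theta$, so $\eta_1\le\eta_0$. Furthermore, $s\ge0$ and Lemma~\ref{lem:trees} give
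\[
\eta_1r\ge Bf\ge-196\theta z\ge-\kappa z
\]
on all live edges, whether sampled or not. Hence $\eta\ge\eta_1$. Either the iteration stops, or~\eqref{eq:gain} yields $D(\eta r)\le-\theta/2+\theta/20\le-\theta/4$.

Second, assume that $\Gamma(\eta's)<\theta$ for all $\eta'$. Then $Y=\{e\in E\mid s_e>0\}$ satisfies $\tau(Y)\le\theta/\kappa$. The lucky event is $H\cap Y=\emptyset$, which has probability at least $7/8$. It implies that $s$, and therefore $r$, vanishes on the connected graph $H$. So $r=s$. Now~\eqref{eq:search} gives $\eta_0=\infty$, and the iteration stops.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:assign}]
We run at most $I=\lceil20\Phi_0/\theta\rceil=\Ot(n)$ iterations. Assume that no failure occurs. We first show by induction that all states are valid.

By Lemmas~\ref{lem:step} and~\ref{lem:iter}, the slack after any step satisfies $x^{*\top}z\le\Phi_0+I\theta/20<Z$. All live slacks are positive and $x^*$ is integral, so no edge in the support of $x^*$ is removed. Move guarantees the upper bound on the live slacks. For the lower bound, note that all slacks increase if $\tilde w(E)>2Q$. Otherwise Lemma~\ref{lem:sparse} with $f=\one_U$ gives $w(E)\le3Q$. Then $z_e=\tau_e/w_e\ge1/(3nQ)$ before the step, and $z_e\ge(1-\kappa)/(3nQ)\ge n^{-4}$ after it.

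Conditioned on the past, each iteration is lucky with probability at least $3/4$; iterations after a stop or a failure count as lucky. So w.h.p.\ at least $I/2$ iterations are lucky. If the algorithm had not stopped, the final potential would be at most $\Phi_0-I\theta/8+I\theta/40<0$, which is impossible in a valid state. Hence w.h.p.\ we obtain $\pi$ with $c+B\pi=s$, and by Lemma~\ref{lem:ds} this takes time $\Ot(n^2)$.

By Lemma~\ref{lem:support} the edges with $s_e=0$ contain a perfect matching. We find one with the algorithm of~\cite{BLN}, which w.h.p.\ computes a maximum matching of a bipartite graph with $m$ edges in time $\Ot(m+n^{1.5})$. Finally we check the conditions of the theorem in time $\Oh(n^2)$. We restart if the check fails, if an operation is undefined, or if the time bound is exceeded. The expected number of attempts is constant.
\end{proof}

\section{Maintaining the Slacks}
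\label{sec:ds}
This section proves Lemma~\ref{lem:ds}. We partition the live edges into expanders on which the slacks are nearly equal. A step may multiply $\beta$ by an arbitrary factor, so each expander needs a potential which cancels its costs as far as possible. Sect.~\ref{sec:cancel} constructs these potentials, and Sect.~\ref{sec:clusters} describes the operations.

Fix $\phi=\Theta(1/\log^3n)$ such that Lemma~\ref{lem:sw}\,i) leaves at least half of the edges inside the parts. Let $\ell=\Ot(1)$ be a number of steps after which the lazy walk on any $\phi/6$-expander is at each vertex with at least half its stationary probability.

\subsection{Cancelling the costs on an expander}
\label{sec:cancel}

\begin{lemma}
\label{lem:walks}
In a $\phi/6$-expander with $m$ edges we can draw a vertex $o$ and, for every vertex $v$, a walk $P_v$ of at most $\ell$ edges from $o$ to $v$ with the following property. For each fixed edge set $Y$, the vertices $v$ for which $P_v$ meets $Y$ have expected volume at most $2\ell|Y|$. Drawing the walks and computing their signed costs takes time $\Ot(m)$.
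\end{lemma}
\begin{proof}
Draw $o$ from the stationary distribution, and let $P_v$ be the lazy walk of $\ell$ steps from $o$ conditioned to end at $v$. After computing the distributions of the first $\ell$ steps, we sample each $P_v$ backwards from $v$. Given $o$, the unconditioned walk ends at $v$ with probability at least $\deg v/(4m)$. So the expected volume is at most $4m$ times the probability that a stationary lazy walk of $\ell$ steps meets $Y$. This probability is at most $\ell|Y|/(2m)$.
\end{proof}

\begin{lemma}
\label{lem:gauge}
Let $X$ be a $\phi$-expander with $m\ge1$ edges and costs $c$. In time $\Ot(m)$ we can compute a $\phi/6$-expander $X'\subseteq X$ with at least $m/2$ edges, a potential $\gamma$ and a number $\rho\ge0$ such that $|c+B\gamma|\le\rho$ on $X'$. W.h.p., for every $\pi$ more than $\phi m/(100\ell)$ edges $e$ of $X$ satisfy $|(c+B\pi)_e|\ge\rho/(2\ell+1)$.
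\end{lemma}
\begin{proof}
Let $i=\lfloor\phi m/(100\ell)\rfloor$ and $j=\lfloor\phi m/20\rfloor\ge5\ell i$. Let $\mu$ be the minimum over $\pi$ of the $(i+1)$-th largest entry of $|c+B\pi|$ on $X$. It is attained, being the best value of finitely many linear programs. Fix a minimizer and let $Y$ consist of the edges with its $i$ largest absolute entries.

Draw walks by Lemma~\ref{lem:walks} and let $\gamma_v$ be the signed cost of $P_v$. For $e=uv$, the value $(c+B\gamma)_e$ is the signed cost of the closed walk formed by $P_u$, $e$ and the reverse of $P_v$. If this walk avoids $Y$, the absolute value is at most $(2\ell+1)\mu$. With probability at least $1/2$ there are at most $4\ell i+i\le j$ exceptions.

We repeat this $\Oh(\log n)$ times and keep the potential $\gamma$ for which the $(j+1)$-th largest entry $\rho$ of $|c+B\gamma|$ is smallest. W.h.p.\ $\rho\le(2\ell+1)\mu$, which gives the last claim. To obtain $X'$ we delete the edges with the $j$ largest absolute entries and apply Lemma~\ref{lem:sw}\,ii). At most $j+8j/\phi\le m/2$ edges are lost.
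\end{proof}

\subsection{Clusters}
\label{sec:clusters}
Let $\delta=\kappa/10$ and $\delta'=\delta/(4\ell(2\ell+1))$.

\subparagraph{Building clusters.}
To \emph{cluster} a set of live edges, we first remove those of slack greater than $Z$ from $E$. We split the others into $\Oh(\log^2n)$ groups, each with slacks in an interval $[\lambda,(1+1/\nu)\lambda)$. As long as a group has at least $n$ unassigned edges, we decompose them by Lemma~\ref{lem:sw}\,i) and apply Lemma~\ref{lem:gauge} to every part $X$ which has an edge. Each resulting $X'$ becomes a \emph{cluster}, and we call $X$ its \emph{origin}. A round assigns at least a quarter of the remaining edges. At the end, each unassigned edge forms a cluster $X'=X$ of its own, with $\rho=0$.

For $m$ edges this takes time $\Ot(m+n)$. Each vertex lies in $\Ot(1)$ of the new clusters on average, and each edge lies in $\Oh(\log n)$ of their origins. A cluster stores $X'$, $\lambda$, $\gamma$, $\rho$, the current value $\beta^X$ of $\beta$, and the current values $y^X$ of $y$ on its vertices. We denote the slack at that time by $z^X$.

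Initially a cluster \emph{holds} all its edges. Later it \emph{releases} edges, and it is discarded when it holds none. At the start of an iteration every live edge is held by exactly one cluster. We maintain that the edges held by a cluster form a $\phi/36$-expander and satisfy
\begin{equation}
\label{eq:held}
|z_e-z^X_e|\le3\delta\lambda.
\end{equation}

\subparagraph{Sample.}
By~\eqref{eq:held}, the conductances $z_e^{-\nu}$ of the edges held by one cluster differ by a constant factor. Rayleigh monotonicity and the resistance bound for expanders give
\[
\tau_{uv}=\Oh(\phi^{-2})\,(1/\deg u+1/\deg v),
\]
where the degrees count the edges held by this cluster. For a number $A=\Ot(1)$, let every vertex $v$ of every cluster mark each of its held edges independently with probability $\min\{1,A/\deg v\}$. By drawing the gaps between marked positions in an adjacency array, this takes time $\Ot(1)$ per vertex of a cluster, w.h.p. For suitable $A$, each edge is marked with a known probability which is at least $\min\{1,A'\tau_e\}$, for any prescribed $A'=\Ot(1)$.

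We apply Lemma~\ref{lem:ss}\,i) to one such marking and Lemma~\ref{lem:ss}\,ii) to the resulting graph, both with $\zeta=\xi/10$. This defines $\hat\tau_e$ for all live edges, and each value can be evaluated in time $\Ot(1)$. A sample of a given rate is obtained from a fresh marking by discarding marked edges with the appropriate probabilities.

\subparagraph{Probe.}
Let $z'=z+d=\beta'c+By'$. For each cluster we compute $f=y'-y^X-(\beta'-\beta^X)\gamma$ on the vertices of $X'$. Then $\beta'\ge\beta^X$, and on the edges of $X'$
\begin{equation}
\label{eq:diff}
z'-z^X=(\beta'-\beta^X)(c+B\gamma)+Bf.
\end{equation}
\begin{enumerate}
\item If $(\beta'-\beta^X)\rho>\delta\lambda/(4\ell)$, the cluster releases all its held edges.
\item Otherwise let $\bar f$ be a median of $f$, where the vertices are weighted by their degrees in the initial graph $X'$. The cluster releases the held edges at all vertices $v$ with $|f_v-\bar f|>\delta\lambda$. We pass them as deletions to Lemma~\ref{lem:sw}\,ii), applied to $X'$, and also release the edges at pruned vertices. If the number of deletions would exceed the limit of that lemma, the cluster releases all its held edges.
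\end{enumerate}
We return the released edges. By~\eqref{eq:diff}, an edge which is still held satisfies $|z'_e-z^X_e|\le3\delta\lambda$. Together with~\eqref{eq:held} this gives $|d_e|\le6\delta\lambda\le\kappa z_e$, as required. For $d=\infty\cdot r$, all tests compare affine functions of $\eta$, and we decide them for $\eta\to\infty$. The outcome agrees with that for every sufficiently large finite $\eta$.

\subparagraph{Move.}
We update $\beta$ and $y$. The new slack lies between $z$ and $z'$, so~\eqref{eq:held} is preserved for the held edges. The released edges are reinserted by the logarithmic method~\cite{BS}. The initial clusters are kept apart, and all others are arranged in levels $0,1,\dots$. In iteration $t$, let $2^i$ be the largest power of two dividing $t$. Level $i$ is empty at this time. We discard the clusters of levels $0,\dots,i-1$, and cluster their held edges together with the released edges to form level $i$. An edge has slack at most $Z$ when it enters a cluster, so by~\eqref{eq:held} all live slacks are at most $\frac32Z$.

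\medskip
It remains to bound the number of releases. For a cluster with origin $X$, let $Y_X$ be the set of edges $e$ of $X$ for which $|z'_e-z^X_e|>\delta'\lambda$ in some probe during the lifetime of the cluster. Here $e$ need not be held, or even live, at the time of the probe.

\begin{lemma}
\label{lem:release}
Unless a failure occurs in its construction, a cluster with origin $X$ releases $\Oh(\ell|Y_X|/\phi)$ edges.
\end{lemma}
\begin{proof}
Let $X$ have $m$ edges. Suppose that rule 1 applies in some probe. The vector $(z'-z^X)/(\beta'-\beta^X)$ has the form $c+B\pi$. By Lemma~\ref{lem:gauge}, more than $\phi m/(100\ell)$ edges of $X$ satisfy
\[
|z'_e-z^X_e|\ge(\beta'-\beta^X)\rho/(2\ell+1)>\delta'\lambda.
\]
So $m\le100\ell|Y_X|/\phi$, and we are done.

Now suppose that rule 1 never applies. By~\eqref{eq:diff}, in every probe each edge of $X'$ outside $Y_X$ satisfies $|(Bf)_e|\le\delta\lambda/(2\ell)$. Lemma~\ref{lem:walks} shows that there exist a vertex $o$ and a vertex set $J$ of volume at most $2\ell|Y_X|$ in $X'$, such that every vertex outside $J$ is joined to $o$ by at most $\ell$ such edges. If $J$ has at least half the volume of $X'$, then $X'$ has at most $2\ell|Y_X|$ edges, and we are done again.

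Otherwise, in every probe the vertices outside $J$ satisfy $|f_v-f_o|\le\delta\lambda/2$ and carry more than half the volume. Hence $|\bar f-f_o|\le\delta\lambda/2$, and only vertices of $J$ can have $|f_v-\bar f|>\delta\lambda$. They cause at most $2\ell|Y_X|$ deletions in total. Pruning and the limit on the deletions increase the number of released edges by a factor $\Oh(1/\phi)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ds}]
Correctness was shown above. Each construction uses fresh random bits, and its guarantee concerns all later probes at once. So the arguments may depend on earlier random choices.

There are $\Oh(\log n)$ levels. The clusters therefore have $\Ot(n)$ vertices in total at any time, and an iteration takes time $\Ot(n)$ apart from releasing and clustering edges. Between two releases an edge only moves to higher levels. The total time is thus $\Ot(n^2+In+R)$, where $R$ is the number of releases.

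For a probe $d$ and a live edge $e$ call $\min\{\kappa,|d_e|/z_e\}$ the \emph{movement} of $e$. Since $\tau_e\ge1/n$, the movements in one probe sum to at most $n\Gamma(d)\le n$. Suppose that an edge $e$ of an origin $X$ stays live during the lifetime of the cluster, and that its movements in this period sum to less than $\delta'/4$. Every step is a fraction of the probed vector, so each probe satisfies
\[
|z'_e-z^X_e|\le(\exp(\delta'/4)-1)\,z^X_e\le\delta'\lambda,
\]
and $e\notin Y_X$. Each element of $Y_X$ can therefore be charged to its removal from $E$, or to movement $\delta'/4$, within the lifetime of the cluster. At any time an edge lies in $\Oh(\log^2n)$ origins of existing clusters. Hence
\[
\sum_X|Y_X|=\Oh(\log^2n)\,(n^2+In/\delta'),
\]
and Lemma~\ref{lem:release} gives $R=\Ot(n^2+In)$.
\end{proof}

\section{Largest Weight Common Subtree Embeddings}
\label{sec:trees}
We now return to the recursion of Lemma~\ref{lem:rec}. The graphs $G_{uv}$ may be very unbalanced, and we need their MWM weights after the removal of single vertices. Kao et al.~\cite{KLST00} call this the \emph{all-cavity} matching problem and solve it by a path computation. We use the same idea after shrinking the larger side.

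\begin{lemma}
\label{lem:cavity}
Let $G$ be a complete bipartite graph with sides of sizes $1\le k\le l$ and weights in $\mathbb R\cup\{-\infty\}$. A MWM of $G$ and the values $\mwm(G-a)$ for all vertices $a$ can be computed in expected time $\Oh(kl\polylog k)$.
\end{lemma}
\begin{proof}
Call the vertices of the smaller side rows and the others columns. We replace negative weights by $0$ and add one column of weight $0$; such edges are dropped from the output. This changes none of the values, and we may now restrict attention to matchings which cover all remaining rows.

We first compute a MWM. Let $M$ be optimal for a set $P$ of at least $k$ columns, and let $Y\subseteq P$ be the columns it uses. We claim that for any further set $P'$ of columns, some optimal matching for $P\cup P'$ uses only columns in $Y\cup P'$. Take an optimal matching $M'$ with $|M\cap M'|$ maximum. If it uses a column of $P\setminus Y$, that column starts a path of $M\mathbin\triangle M'$ whose other columns lie in $Y$. Exchanging along this path cannot improve $M$, so it does not worsen $M'$. It increases $|M\cap M'|$, a contradiction. We may therefore add the columns in blocks of $k$ and keep only the $k$ matched columns after each block. This requires $\Oh(l/k)$ applications of Theorem~\ref{thm:assign} to negated weight matrices, padded with zero rows to order at most $2k$.

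Let $M$ be the resulting MWM of $G$ and $Y$ its set of columns. Removing a column outside $Y$ does not change the optimum. For any other vertex $a$, take an optimal matching $M'$ of $G-a$ with $|M\cap M'|$ maximum. The same exchange argument shows that $M\mathbin\triangle M'$ is a single path starting at $a$. So $M'$ uses at most one column outside $Y$, and we may assume that it is a best such column for its row. Hence it suffices to keep $Y$ and one best column outside $Y$ for each row. These at most $2k$ columns are found in time $\Oh(kl)$.

Pad this instance with zeros to a square matrix of order $2k+1$, and let $x_0$ be an added row and $y_0$ an added column. The value for a removed column $y$ is the best weight of a perfect matching without $x_0$ and $y$. The value for a removed row $x$ is the best weight of a perfect matching without $x$ and $y_0$. Theorem~\ref{thm:assign}, applied to the negated matrix, gives a perfect matching $M_0$ and reduced costs $r\ge0$ vanishing on $M_0$. Direct the edges of $M_0$ from columns to rows and all others from rows to columns, with lengths $r$. A perfect matching without a row $x$ and a column $y$ differs from $M_0$ by a directed path from $y$ to $x$ and by cycles of nonnegative length. Its least reduced cost is thus the distance from $y$ to $x$, and its weight is recovered from the potentials. Two runs of Dijkstra's algorithm, one from $y_0$ and one towards $x_0$, yield all values in time $\Oh(k^2)$.
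\end{proof}

\begin{theorem}
\label{thm:main}
Let $T$ and $T'$ be two rooted or two unrooted labeled trees and $\Delta=\min\{\Delta(T),\Delta(T')\}$. For every real weight function $\omega$ and every distance penalty $p$, a LaWeCSE can be computed in expected time $\Oh(|T|\,|T'|\polylog\Delta)$. The output is always optimal. Every algorithm for the problem needs expected time $\Omega(|T|\,|T'|)$ in the worst case.
\end{theorem}
\begin{proof}
We process the vertices $u$ of $T$ from the leaves to the root. The graphs $G_{uv}$ depend only on entries of the children of $u$. So Lemma~\ref{lem:cavity} yields all entries of type $\trtr$ for $u$; a graph with an empty side is trivial. The smaller side of $G_{uv}$ has at most $\Delta$ vertices, and the total expected time for these entries is
\[
\sum_{u\in V(T)}\sum_{v\in V(T')}\Oh\bigl((|C(u)|+1)(|N(v)|+1)\polylog\Delta\bigr)=\Oh(|T|\,|T'|\polylog\Delta).
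\]

For the entries of type $\tsk$ we fix any root of $T'$. A pass towards this root computes $\TabL(u,a,v,\tsk)$ whenever $a$ is the parent of $v$. A pass away from the root computes the rest. When it reaches $v$, all values $\TabL(u,v,y)$ with $y\in N(v)$ are known, and the two largest of them give the maximum over $N(v)\setminus\{a\}$ for every $a$. Both passes take time $\Oh((|C(u)|+1)|T'|)$, which sums to $\Oh(|T|\,|T'|)$.

The final maximum in Lemma~\ref{lem:rec} also takes time $\Oh(|T|\,|T'|)$. Indeed, for each $u$ and $vv'$ it suffices to know the two best children of $u$ for either orientation of $vv'$. We recover an embedding by tracing back through the table. This recomputes at most one MWM for each pair $(u,v)$ and stays within the time bound.

For the lower bound let all labels be distinct, and let all weights be $0$ except for one uniformly random pair of vertices of weight $1$. An optimal embedding must contain this pair. Finding it takes $\Omega(|T|\,|T'|)$ evaluations of $\omega$ in expectation.
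\end{proof}

\section{Conclusions}
The factor $\Delta$ in the running time for largest weight common subtree embeddings can be replaced by $\polylog\Delta$, for rooted and unrooted trees and without any assumption on the weights. With $p=\infty$ the same bound holds for the weighted maximum common subtree problem of~\cite{DKM16}. Removing the remaining factor would, already for two stars, give a linear time algorithm for the dense assignment problem.

The algorithm is randomized and the exponent of the logarithm is large. We count arithmetic operations and have not bounded the bit length of intermediate numbers. Unlike the Hungarian method, we also multiply and divide. It remains open whether a nearly quadratic bound can be achieved deterministically, or with additions and comparisons alone.

\end{document}
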